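\documentclass[10pt]{amsart}

\usepackage{amsmath, amssymb, amsfonts, amsthm}
\usepackage[colorlinks=true, linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}

\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}
\newtheorem{Rmk}[Thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\bbK}{\mathbb K}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbA}{\mathbb A}
\newcommand{\bbP}{\mathbb P}
\newcommand{\calB}{\mathcal B}
\newcommand{\calC}{\mathcal C}
\newcommand{\calI}{\mathcal I}
\newcommand{\calL}{\mathcal L}
\newcommand{\calO}{\mathcal O}
\newcommand{\calP}{\mathcal P}
\newcommand{\calU}{\mathcal U}
\newcommand{\frg}{\mathfrak g}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\Alg}{\mathrm{Alg}}
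\newcommand{\Ass}{\mathrm{Ass}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Sol}{\mathrm{Sol}}
\newcommand{\Emb}{\mathrm{Mor}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\rmIm}{\operatorname{Im}}
\newcommand{\comp}{\operatorname{comp}}

\title[Irreducible components of varieties of algebras]{Irreducible components of varieties of algebras: rigid monomial algebras and the exponent $5/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gabriel asked for the number of irreducible components of the variety of $n$-dimensional associative algebras. We determine the growth of this number up to a logarithmic factor in the exponent. In characteristic zero it lies between $2^{\gamma n^{5/2}}$ and $n^{(4+o(1))n^{5/2}}$ for a constant $\gamma>0$, and the same holds for Lie algebras. The lower bound rests on a family of quadratic monomial algebras with vanishing second Hochschild cohomology, whose modules are configurations of subspaces.
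\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The unital associative multiplications on an $n$-dimensional vector space form an algebraic variety $\Alg_n$. Its irreducible components are the generic families of algebras, from which all other algebras arise by degeneration. In \cite{Gab75}, Gabriel singled out the determination of the number of these components as a main task of the theory. The number is $1,1,2,5,10$ for $n=1,\dots,5$ \cite{Gab75, Maz79}, and for large $n$ even its order of magnitude has remained unknown. Mazzola \cite{Maz79} showed that it grows at least exponentially. Counting path algebras of bipartite quivers, which are rigid, improves this to $2^{cn\log n}$. In the other direction, B\'ezout's theorem gives the bound $2^{n^3}$. We are not aware of better estimates on either side.

The same question has been studied for the variety $\Lie_n$ of Lie algebras, see \cite{Car84, CD84, KN87}, with a similar gap between the lower and the upper bounds. By contrast, the dimensions of both varieties are known asymptotically by work of Neretin \cite{Ner88}.

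In this paper we close the gap up to a logarithm. We write $\comp(X)$ for the number of irreducible components of a variety $X$.

\begin{Thm}[Theorem~\ref{thm: main}]\label{thm: intro}
Let the ground field be algebraically closed of characteristic zero. There is a constant $\gamma>0$ such that, for $X_n=\Alg_n$ and for $X_n=\Lie_n$,
\[
2^{\gamma n^{5/2}}\ \le\ \comp(X_n)\ \le\ n^{(4+o(1))\,n^{5/2}}
\]
for all large $n$. In particular, $\log\comp(X_n)=n^{5/2+o(1)}$. The upper bound holds in every characteristic.
\end{Thm}

One step of our argument is related to the calculation of the Hochschild cohomology of gentle and skew-gentle algebras by Bian, Schroll, Solotar, Wang and Wen \cite{BSSWW}, which extends \cite{CSSS}. They use the complex of parallel paths, where a $2$-cochain replaces a quadratic relation by a parallel path. Apart from the contributions of oriented cycles, such a replacement yields a cohomology class only when the relation is \emph{maximal}, that is, when it cannot be prolonged to a longer path of relations \cite[Section 3.1]{BSSWW}. They then control a deformation by splitting the complex into a part that does not change and a special part \cite[Section 3.2]{BSSWW}.

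We use the same complex, and a similar mechanism, to prove rigidity outside the gentle setting. Given an arbitrary pattern of zero relations between two sets of parallel arrows, we add arrows which prolong each of these relations on both sides. The resulting monomial algebra $B$ is small and has $\HH^2(B)=0$. A one-point extension of $B$ then splits into a part that cannot be deformed, namely $B$, and a special part, namely the module. We are therefore free to prescribe the equations satisfied by the module. The second ingredient is a system of equations with as many components as B\'ezout's theorem allows.

\begin{Thm}[Theorem~\ref{thm: many solutions} and Corollary~\ref{cor: modules}]
In characteristic zero, there is a finite system of noncommutative polynomial equations with integer coefficients whose solutions in matrices of size $52N$ form a variety with at least $2^{N^2}$ irreducible components, for every $N\ge1$. Consequently, there is a fixed finite dimensional monomial algebra whose variety of $d$-dimensional modules has at least $2^{(d/260)^2}$ irreducible components whenever $260$ divides $d$.
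\end{Thm}

The exponent $5/2$ arises as follows. An algebra of dimension $n$ has room for about $\sqrt n$ independent copies of this system, since all products of two arrows have to fit in it, and each copy can use matrices of size proportional to $n$. For the upper bound we show that, in a suitable basis, associativity becomes a \emph{linear} condition once the multiplications by about $\sqrt n$ basis elements are known.

Several of our tools are due to others. We encode equations by incidences following von Staudt; see \cite{KPY23} for matrix coefficients, and \cite{Vak06} for the use of such encodings in moduli problems. The many solutions come from the transversality theorem of Mukhin, Tarasov and Varchenko \cite{MTV09}. The passage to Lie algebras uses the coordinatisation of root graded Lie algebras \cite{BM92}. The strategy of describing most of a multiplication through a small subspace goes back to Sims \cite{Sim65} and is used in \cite{Ner88}. It leads to error terms $O(n^{5/2})$ in the enumeration of $p$-groups and of finite rings \cite{BNV07, BM22}. The differentiation argument in Lemma~\ref{lem: bilinear} is close to the tangent space arguments of \cite{CM22}.

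The paper is organised as follows. Section~\ref{sec: prelim} collects the tools for counting components, the complex of parallel paths and the input from Schubert calculus. In Section~\ref{sec: HH} we construct the algebras $B$ and show that $\HH^2(B)=0$. In Section~\ref{sec: geometric} we interpret their modules as configurations of points and lines, and we construct the system with many components. Section~\ref{sec: number} contains the proofs of the two bounds.

\textbf{Conventions:} the field $\bbK$ is algebraically closed, and its characteristic is arbitrary unless stated otherwise. Varieties may be reducible. Paths are composed from right to left, and modules are left modules. We write $\mathrm e$ for the base of the natural logarithm.

\section{Preliminaries}\label{sec: prelim}

\subsection{Varieties of algebras}\

Let $\Ass_n$ and $\Lie_n$ be the closed subschemes of $\Hom(\bbK^n\otimes\bbK^n,\bbK^n)$ defined by the associative law and by the axioms of a Lie algebra. The unital algebras form an open subset $\Alg_n$ of $\Ass_n$ \cite{Gab75}. The scheme structure is only used in the proof of Lemma~\ref{lem: stable}.

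\begin{Lem}\label{lem: count}
Let $f:X\to Y$ be a morphism of varieties.
\begin{itemize}
\item[$(1)$] If $f$ is surjective, then $\comp(X)\ge\comp(Y)$.
\item[$(2)$] If $f$ is open and each fibre has at most $r$ irreducible components, then $\comp(X)\le r\comp(Y)$.
\end{itemize}
\end{Lem}

\begin{proof}
The first statement holds because images of irreducible sets are irreducible. For the second, remove from each component $X_i$ of $X$ all the other components. The resulting sets $X_i^\circ$ are nonempty, irreducible, open and pairwise disjoint. Each $f(X_i^\circ)$ is irreducible and open, so it is dense in a component of $Y$. If more than $r$ indices gave the same component, then some fibre would meet more than $r$ of the disjoint open sets $X_i^\circ$. It would then have more than $r$ components.
\end{proof}

In particular, $\comp$ does not increase on passing to an open subset, and it does not change on passing to the bundle of bases of a vector bundle. We use the following standard form of B\'ezout's theorem.

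\begin{Lem}\label{lem: bezout}
Let $Z\subseteq\bbA^a\times\bbA^b$ be defined by any number of polynomials of degree at most $2$ in the first $a$ variables and at most $1$ in the last $b$ variables. Then $\comp(Z)\le 2^a\binom{a+b}{a}$.
\end{Lem}

\begin{proof}
Embedded by the forms of bidegree $(2,1)$, the variety $\bbP^a\times\bbP^b$ has degree $2^a\binom{a+b}a$, and $Z$ is an open subset of a linear section of it. Intersecting an irreducible projective variety with a hyperplane either leaves it unchanged or gives components whose degrees add up to at most its degree. The bound follows by cutting with one hyperplane at a time.
\end{proof}

For a finite dimensional associative algebra $B$, let $\Emb_n(B)$ be the scheme of pairs $(A,\iota)$, where $A\in\Ass_n$ and $\iota:B\to A$ is a multiplicative linear map. For a Lie algebra $B$ we define $\Emb_n(B)$ in the same way, with $\Lie_n$ in place of $\Ass_n$. The next lemma is a counting version of the stability theorem of \cite{PR67}.

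\begin{Lem}\label{lem: stable}
Let $\calO$ be an open subset of $\Emb_n(B)$.
\begin{itemize}
\item[$(1)$] Let $B$ be associative and unital. Suppose that for all $(A,\iota)\in\calO$ the element $\iota(1)$ is a unit element of $A$ and $\HH^2(B,A)=0$. Then $\comp(\calO)\le 2^{n\dim B}\comp(\Alg_n)$.
\item[$(2)$] Let $B$ be a semisimple Lie algebra in characteristic zero. Then $\comp(\calO)\le 2^{n\dim B}\comp(\Lie_n)$.
\end{itemize}
\end{Lem}

\begin{proof}
(1) We check that the projection $\calO\to\Alg_n$ is smooth. Let $R'\to R$ be a surjection of local Artinian $\bbK$-algebras with one-dimensional kernel, and let $A_{R'}$ be a deformation of $A$ over $R'$. Suppose that $\iota$ has been lifted to a multiplicative map $B\to A_R$, and choose a linear lift $\tilde\iota:B\to A_{R'}$ of this map. The defect $\tilde\iota(b)\tilde\iota(b')-\tilde\iota(bb')$ is a Hochschild $2$-cocycle of $B$ with values in $A$. It is the coboundary of some $\psi$, and then $\tilde\iota-\psi$ is multiplicative.

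Hence the projection is smooth, and so it is open. Each fibre is open in a subvariety of $\Hom(B,A)\cong\bbA^{n\dim B}$ defined by equations of degree at most $2$. We conclude by Lemma~\ref{lem: count} and by Lemma~\ref{lem: bezout} with $b=0$.

(2) The proof is the same. The defect is now a Lie algebra $2$-cocycle, and it is a coboundary by Whitehead's lemma.
\end{proof}

\subsection{The complex of parallel paths}\label{subsec: parallel}\

Let $B=\bbK Q/\langle R\rangle$, where $R$ is a set of paths of length $2$. The set $\calB$ of paths with no subpath in $R$ is a basis of $B$. Let $\Gamma_j$ be the set of paths of length $j$ all of whose subpaths of length $2$ lie in $R$. Thus $\Gamma_1=Q_1$ and $\Gamma_2=R$.

Bardzell's resolution \cite{Bar97}, which is the monomial case of the resolution of \cite{CS15}, shows that $\HH^*(B)$ is the cohomology of a complex $\bbK(\Gamma\|\calB)$. This is the complex used in \cite[Section 2.3]{BSSWW}. A $j$-cochain assigns to each $\gamma\in\Gamma_j$ a linear combination of the paths in $\calB$ with the same source and target as $\gamma$. We need the two differentials
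\begin{equation}\label{eq: differentials}
(d^1\psi)(\alpha_2\alpha_1)=\alpha_2\psi(\alpha_1)+\psi(\alpha_2)\alpha_1,\qquad
(d^2\varphi)(\alpha_3\alpha_2\alpha_1)=\alpha_3\varphi(\alpha_2\alpha_1)-\varphi(\alpha_3\alpha_2)\alpha_1,
\end{equation}
where the $\alpha_i$ are arrows and the products are taken in $B$.

\subsection{Schubert calculus for osculating flags}\

Let $E_M\subset\bbC[t]$ be the space of polynomials of degree less than $M$. For $z\in\bbC$, let $F_i(z)\subseteq E_M$ be the $i$-dimensional subspace of multiples of $(t-z)^{M-i}$. Fix $d\le M$. A partition $\lambda$ with at most $d$ parts, each at most $M-d$, defines the Schubert variety
\[
\Omega_\lambda(z)=\{W\subseteq E_M\mid \dim W=d,\ \dim(W\cap F_{M-d+i-\lambda_i}(z))\ge i\text{ for }1\le i\le d\}.
\]
We write $V_\lambda$ for the irreducible $\GL_d$-module of highest weight $\lambda$.

\begin{Thm}[Mukhin, Tarasov and Varchenko \cite{MTV09}]\label{thm: MTV}
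Let $z_1,\dots,z_r$ be distinct real numbers, and let $\lambda^1,\dots,\lambda^r$ be partitions as above with $\sum_j|\lambda^j|=d(M-d)$. Then the varieties $\Omega_{\lambda^j}(z_j)$ intersect transversally. Their intersection is therefore a finite set, whose cardinality is the multiplicity of $\det^{M-d}$ in $V_{\lambda^1}\otimes\cdots\otimes V_{\lambda^r}$.
\end{Thm}

\section{Hochschild cohomology of configuration algebras}\label{sec: HH}

\subsection{Prolonging the relations}\

\begin{Def}
A \emph{configuration} is a triple $\calC=(\calP,\calL,\calI)$ consisting of a finite set $\calP$ of \emph{points}, a finite set $\calL$ of \emph{lines} and a set $\calI\subseteq\calL\times\calP$ of \emph{incidences}. Its quiver has vertex set $\{1,2,3\}\sqcup\calP\sqcup\calL$ and arrows
\[
p\xrightarrow{\ a_p\ }1\xrightarrow{\ v_p\ }2\xrightarrow{\ w_\ell\ }3\xrightarrow{\ b_\ell\ }\ell
\qquad(p\in\calP,\ \ell\in\calL).
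\]
The \emph{configuration algebra} $B_\calC$ is the quotient of the path algebra by the relations
\[
w_\ell v_p\quad((\ell,p)\in\calI),\qquad v_qa_p\quad(q\ne p),\qquad b_\ell w_m\quad(m\ne\ell).
\]
\end{Def}

The basis $\calB$ consists of the trivial paths, the arrows, the paths $v_pa_p$ and $b_\ell w_\ell$, and the four paths
\[
w_\ell v_p,\qquad w_\ell v_pa_p,\qquad b_\ell w_\ell v_p,\qquad b_\ell w_\ell v_pa_p
\]
for each $(\ell,p)\notin\calI$. Hence
\begin{equation}\label{eq: dim B}
\dim B_\calC\le 4(|\calP|+1)(|\calL|+1).
\end{equation}

\begin{Prop}\label{prop: HH2}
For every configuration $\calC$ we have $\HH^2(B_\calC)=0$.
\end{Prop}

\begin{proof}
Let $\varphi$ be a $2$-cocycle. The only basis path parallel to $v_qa_p$ is $v_pa_p$, and the only one parallel to $b_\ell w_m$ is $b_\ell w_\ell$. So we can write
\[
\varphi(v_qa_p)=\lambda_{qp}\,v_pa_p,\qquad \varphi(b_\ell w_m)=\mu_{\ell m}\,b_\ell w_\ell .
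\]
Define a $1$-cochain $\psi$ by $\psi(a_p)=\psi(b_\ell)=0$ and
\[
\psi(v_q)=\sum_{p\ne q}\lambda_{qp}v_p,\qquad \psi(w_m)=\sum_{\ell\ne m}\mu_{\ell m}w_\ell .
\]
By \eqref{eq: differentials}, $d^1\psi$ agrees with $\varphi$ on these two kinds of relations. After subtracting $d^1\psi$, we may assume that $\varphi$ vanishes on them.

Now let $(\ell,p)\in\calI$, and write $\varphi(w_\ell v_p)=\sum_{(m,q)\notin\calI}c_{mq}\,w_mv_q$. For $q\ne p$, the relation $w_\ell v_p$ prolongs to $w_\ell v_pa_q\in\Gamma_3$. The cocycle condition on this path reads
\[
0=\varphi(w_\ell v_p)\,a_q=\sum_{m\,:\,(m,q)\notin\calI}c_{mq}\,w_mv_qa_q .
\]
Therefore $c_{mq}=0$ whenever $q\ne p$. In the same way, the path $b_mw_\ell v_p\in\Gamma_3$ gives $c_{mq}=0$ whenever $m\ne\ell$. The remaining pair $(m,q)=(\ell,p)$ lies in $\calI$, so it does not occur in the sum. Thus $\varphi=0$.
\end{proof}

\begin{Ex}
Let $\calP=\{p,q\}$, $\calL=\{\ell,m\}$ and $\calI=\{(\ell,p)\}$. In the algebra supported on the vertices $1,2,3$ alone, the relation $w_\ell v_p$ is maximal. The cochain $w_\ell v_p\mapsto w_mv_q$ is a cocycle and is not a coboundary, and it deforms the relation into $w_\ell v_p=t\,w_mv_q$. In $B_\calC$ this cochain fails the cocycle condition on the path $w_\ell v_pa_q$.
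\end{Ex}

\subsection{From modules to algebras}\

For $N\ge1$, let $X_N(\calC)$ be the variety of families of matrices $v(p)$ of size $3N\times N$ and $w(\ell)$ of size $N\times3N$ such that
\[
w(\ell)\,v(p)=0\qquad\text{for all }(\ell,p)\in\calI.
\]
This is the variety of $B_\calC$-modules with dimensions $N,3N,N$ at the vertices $1,2,3$ and dimension zero at all other vertices.

\begin{Prop}\label{prop: modules to algebras}
If $n\ge\dim B_\calC+5N+1$, then $\comp(\Alg_n)\ge2^{-n^2}\comp(X_N(\calC))$.
\end{Prop}

\begin{proof}
Put $j=n-\dim B_\calC-5N-1$ and $B=B_\calC\times\bbK\times\bbK^j$. Let $e_0$ be the unit element of the middle factor. Each $M\in X_N(\calC)$ gives an $n$-dimensional algebra
\[
A_M=\begin{pmatrix}B_\calC&M\\0&\bbK\end{pmatrix}\times\bbK^j,
\]
which contains $B$.

Let $e,e'$ be vertex idempotents of $B$, including those of the factors $\bbK$. For $(A,\iota)\in\Emb_n(B)$, the operator $a\mapsto\iota(e)a\iota(e')$ on $A$ is idempotent, so its rank is locally constant on $\Emb_n(B)$. Let $\calO$ be the open subset on which $\iota$ is injective and all these ranks are the same as for the algebras $A_M$.

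Let $(A,\iota)\in\calO$. The ranks add up to $n$, so $\iota(1)$ is a unit element of $A$. Moreover, as a $B$-bimodule,
\[
A=\iota(B)\oplus M',\qquad M'=\bigoplus_{i=1}^3\iota(e_i)A\iota(e_0),
\]
and the three summands of $M'$ have dimensions $N,3N,N$. The complex computing $\HH^*(B,A)$ splits accordingly. We have $\HH^2(B,B)=\HH^2(B_\calC)=0$ by Proposition~\ref{prop: HH2}. The central idempotent $e_0$ of $B$ acts on $M'$ as zero on the left and as the identity on the right. Since the two actions of a central element agree on Hochschild cohomology, $\HH^*(B,M')=0$. Lemma~\ref{lem: stable} now gives $\comp(\calO)\le2^{n^2}\comp(\Alg_n)$.

The three summands of $M'$ form vector bundles over $\calO$. Let $\calO'\to\calO$ be the bundle of their bases, so that $\comp(\calO')=\comp(\calO)$. The matrices of left multiplication by $\iota(v_p)$ and $\iota(w_\ell)$ define a morphism $\calO'\to X_N(\calC)$. The algebras $A_M$ show that it is surjective. Hence $\comp(\calO)\ge\comp(X_N(\calC))$.
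\end{proof}

\section{Geometric interpretation of the modules}\label{sec: geometric}

We think of the matrices $v(p)$ and $w(\ell)$ as points and lines of a projective plane over the ring of $N\times N$ matrices. In this section we use this picture to show that $X_N(\calC)$ can have very many components.

\subsection{Matrix equations as incidences}\

An \emph{elementary system} $\Sigma$ consists of a finite set of variables, two of which are called $0$ and $1$, and a finite set of equations of the form $\eta=\alpha\xi+\beta$, where $\alpha,\beta,\xi,\eta$ are variables. Its \emph{size} is the number of variables plus the number of equations. Let $\Sol_N(\Sigma)$ be the variety of solutions $x=(x_\xi)$ in $N\times N$ matrices for which $x_0$ is the zero matrix and $x_1$ is the identity.

Products, sums, negatives and equalities are all expressed by elementary equations. By naming intermediate results, we can therefore rewrite any finite system of noncommutative polynomial equations with integer coefficients as an elementary system with isomorphic solution varieties.

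\begin{Prop}\label{prop: staudt}
For every elementary system $\Sigma$ of size $m$ there is a configuration $\calC$ such that $\dim B_\calC\le48(m+1)^2$ and $\comp(X_N(\calC))\ge\comp(\Sol_N(\Sigma))$ for all $N\ge1$.
\end{Prop}

\begin{proof}
The points and lines of $\calC$ are the formal symbols in Table~\ref{table: staudt}. Here $\xi$ runs over the variables, and $\varepsilon$ runs over the equations $\eta=\alpha\xi+\beta$. The incidences are those in the last column, together with the following ones:
\[
p^0_\xi\text{ lies on }u_0,\qquad p^1_\xi\text{ lies on }u_1,\qquad p_\varepsilon\text{ lies on }u_\xi\text{ and on }h_\eta .
\]
We have $|\calP|\le4m+1$ and $|\calL|\le3m+2$, so \eqref{eq: dim B} gives the bound on the dimension.

\begin{table}[ht]
\centering
{\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|c||c|c|l|}
\hline
point $p$ & blocks of $v(p)$ & line $\ell$ & blocks of $w(\ell)$ & points on $\ell$\\ \hline
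$p_\infty$ & $(0,\underline1,0)$ & $\ell_\infty$ & $(0,0,\underline1)$ & $p_\infty$, all $q_\xi$\\ \hline
$q_\xi$ & $(\underline1,x_\xi,0)$ & $\ell_\Delta$ & $(1,\underline{-1},0)$ & all $p_\xi$\\ \hline
$p_\xi$ & $(x_\xi,x_\xi,\underline1)$ & $h_\xi$ & $(0,\underline{-1},x_\xi)$ & $q_0,\ p_\xi,\ p^0_\xi,\ p^1_\xi$\\ \hline
$p^0_\xi$ & $(0,x_\xi,\underline1)$ & $u_\xi$ & $(\underline{-1},0,x_\xi)$ & $p_\infty,\ p_\xi$\\ \hline
$p^1_\xi$ & $(1,x_\xi,\underline1)$ & $s_\xi$ & $(x_\xi,\underline{-1},0)$ & $p_0,\ p^1_\xi,\ q_\xi$\\ \hline
$p_\varepsilon$ & $(x_\xi,x_\eta,\underline1)$ & $g_\varepsilon$ & $(x_\alpha,\underline{-1},x_\beta)$ & $q_\alpha,\ p^0_\beta,\ p_\varepsilon$\\ \hline
\end{tabular}}
\medskip
\caption{The configuration of an elementary system. The matrices $v(p)$ are block columns and the matrices $w(\ell)$ are block rows.}
\label{table: staudt}
\end{table}

For $x\in\Sol_N(\Sigma)$, the matrices in the table satisfy all the incidences. They define a point of $X_N(\calC)$, which we call the standard point of $x$. We construct an open subset of $X_N(\calC)$ containing all standard points, and a morphism from it to $\Sol_N(\Sigma)$ which sends the standard point of $x$ to $x$. The proposition then follows from Lemma~\ref{lem: count}.

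First we require that the square matrix $g=\big(v(q_0),v(p_\infty),v(p_0)\big)$ be invertible, and that the three blocks $c_1,c_2,c_3$ of $g^{-1}v(p_1)$ be invertible. We put $g'=g\operatorname{diag}(c_1,c_2,c_3)$ and replace each $v(p)$ by $g'^{-1}v(p)$ and each $w(\ell)$ by $w(\ell)g'$. Next we require that the blocks in the underlined positions be invertible. We multiply each $v(p)$ on the right, and each $w(\ell)$ on the left, so that these blocks take their underlined values. All these requirements are open. The operations are regular, preserve the incidences and fix the standard points.

After this normalisation, $q_0$, $p_\infty$, $p_0$ and $p_1$ have blocks $(1,0,0)$, $(0,1,0)$, $(0,0,1)$ and $(1,1,1)$. The incidences determine the other matrices in the following order.
\begin{itemize}
\item The line $\ell_\infty$ contains $q_0$ and $p_\infty$, so it is $(0,0,1)$. Hence each $q_\xi$ has the form $(1,*,0)$.
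\item The line $\ell_\Delta$ contains $p_0$ and $p_1$, so it is $(1,-1,0)$. Hence $p_\xi=(x_\xi,x_\xi,1)$ for a matrix $x_\xi$, with $x_0=0$ and $x_1=1$.
\item The line $h_\xi$ contains $q_0$ and $p_\xi$, and $u_\xi$ contains $p_\infty$ and $p_\xi$. So both are as in the table. A point with last block $1$ on $u_\xi$ and $h_\eta$ equals $(x_\xi,x_\eta,1)$. Hence $p^0_\xi$, $p^1_\xi$ and $p_\varepsilon$ are as in the table.
\item The line $s_\xi$ contains $p_0$ and $p^1_\xi$, so it is $(x_\xi,-1,0)$. Hence $q_\xi=(1,x_\xi,0)$.
\item The line $g_\varepsilon$ contains $q_\alpha$ and $p^0_\beta$, so it is $(x_\alpha,-1,x_\beta)$.
\end{itemize}
Finally, the incidence of $g_\varepsilon$ and $p_\varepsilon$ says that $x_\eta=x_\alpha x_\xi+x_\beta$. Thus $(x_\xi)\in\Sol_N(\Sigma)$, and this defines the required morphism.
\end{proof}

\subsection{A system with many components}\

We begin with a Schubert problem which has many solutions but involves only a bounded number of subspaces. The dimension count below is a familiar way of finding large Littlewood--Richardson coefficients, compare \cite{PPY19}.

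\begin{Lem}\label{lem: schubert}
Let $N\ge1$ and $M=52N$. The set
\[
\Omega=\{W\subseteq E_M\mid\dim W=2N,\ \dim(W\cap F_{50N}(z))\ge N\text{ for }z=1,\dots,100\}
\]
is finite and has at least $2^{N^2}$ elements.
\end{Lem}

\begin{proof}
Let $d=2N$, and let $\lambda$ be the partition with $N$ parts equal to $N$. Then $\Omega=\bigcap_z\Omega_\lambda(z)$ and $100\,|\lambda|=d(M-d)$. Put $V=V_\lambda$. By Theorem~\ref{thm: MTV}, $\Omega$ is finite and $|\Omega|$ is the multiplicity of $\det^{50N}$ in $V^{\otimes100}$. Write $V^{\otimes50}=\bigoplus_\mu V_\mu^{\oplus m_\mu}$. Since $V\cong V^*\otimes\det^N$, we obtain
\[
|\Omega|=\dim\End_{\GL_d}(V^{\otimes50})=\sum_\mu m_\mu^2\ \ge\ \sum_\mu m_\mu\ \ge\ \frac{(\dim V)^{50}}{\max_{m_\mu\ne0}\dim V_\mu}.
\]
Weyl's dimension formula gives
\[
\dim V=\prod_{1\le i\le N<j\le2N}\Big(1+\frac N{j-i}\Big)\ge\Big(\frac32\Big)^{N^2}.
\]
If $m_\mu\ne0$, then all parts of $\mu$ lie between $0$ and $50N$. Each value of $j-i$ occurs for at most $2N$ pairs $i<j$, so the same formula gives
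\[
\dim V_\mu\le\prod_{r=1}^{2N}\Big(1+\frac{50N}r\Big)^{2N}=\binom{52N}{2N}^{2N}\le(26\,\mathrm e)^{4N^2}.
\]
The claim follows, because $(3/2)^{50}>6\cdot10^8$ and $(26\,\mathrm e)^4<3\cdot10^7$.
\end{proof}

Let $\Sigma_0$ be an elementary system obtained by rewriting the following equations in the variables $D$, $H$, $U$, $P_z$ and $L_z$, where $z=1,\dots,100$:
\begin{gather*}
DH-HD=D,\qquad U^2=U,\qquad P_z^2=P_z,\qquad L_z^2=L_z,\\
(1-P_z)(H-zD)P_z=0,\qquad UL_z=L_z,\qquad P_zL_z=L_z .
\end{gather*}

\begin{Thm}\label{thm: many solutions}
If $\bbK$ has characteristic zero, then $\comp(\Sol_{52N}(\Sigma_0))\ge2^{N^2}$ for all $N\ge1$.
\end{Thm}

\begin{proof}
The variety is defined over $\mathbb Q$, so we may assume that $\bbK=\bbC$. Put $M=52N$. Let $\calU_0$ be the subset of $\Sol_M(\Sigma_0)$ on which $D^{M-1}\ne0$ and the idempotents $U$, $P_z$, $L_z$ have ranks $2N$, $50N$, $N$. It is open, since the rank of an idempotent is locally constant.

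Consider a point of $\calU_0$. The first equation gives $D^jH=(H+j)D^j$ for all $j\ge1$. Taking traces shows that $D$ is nilpotent, so $D$ is a single Jordan block. The same identity shows that $H$ preserves each $\Ker D^j$. If $H$ acts on $\Ker D$ by the scalar $c$, then it acts on $\Ker D^{j+1}/\Ker D^j$ by $c+j$. In particular, $c=\operatorname{tr}(H)/M-(M-1)/2$.

Let $v$ be an eigenvector of $H$ with eigenvalue $c+M-1$. Then $D^{M-1}v\ne0$, and we define an isomorphism
\[
\theta:\bbC^M\to E_M,\qquad D^jv\mapsto(d/dt)^j\,t^{M-1}\qquad(0\le j<M).
\]
It transforms $D$ into $d/dt$ and $H$ into $t\,d/dt+c$. The vector $v$ is unique up to a scalar. Locally on $\calU_0$ it can be chosen as a fixed column of the rank one matrix $\prod_{j=0}^{M-2}(H-c-j)$. Hence $\theta(\rmIm U)$ and $\theta(\rmIm P_z)$ define morphisms from $\calU_0$ to Grassmannians of $E_M$.

The subspace $\theta(\rmIm P_z)$ is invariant under $(t-z)\,d/dt$. This operator has distinct eigenvalues, with eigenvectors $(t-z)^j$, so it has only finitely many invariant subspaces. One of them is $F_{50N}(z)$. The subset $\calU\subseteq\calU_0$ on which $\theta(\rmIm P_z)=F_{50N}(z)$ for all $z$ is therefore open.

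On $\calU$, the intersection of $\theta(\rmIm U)$ with $F_{50N}(z)$ contains the $N$-dimensional space $\theta(\rmIm L_z)$. So $\theta(\rmIm U)$ defines a morphism from $\calU$ to the finite set $\Omega$ of Lemma~\ref{lem: schubert}. This morphism is surjective. Indeed, given $W\in\Omega$, take $D=d/dt$ and $H=t\,d/dt$ on $E_M$. Then take for $U$, $P_z$ and $L_z$ any projections onto $W$, onto $F_{50N}(z)$ and onto an $N$-dimensional subspace of $W\cap F_{50N}(z)$. By Lemma~\ref{lem: count},
\[
\comp(\Sol_M(\Sigma_0))\ge\comp(\calU)\ge|\Omega|\ge2^{N^2}.\qedhere
\]
\end{proof}

\begin{Cor}\label{cor: modules}
In characteristic zero, there is a finite dimensional quadratic monomial algebra whose variety of modules of dimension $260N$ has at least $2^{N^2}$ irreducible components for every $N\ge1$.
\end{Cor}

\begin{proof}
Take $B_\calC$, where $\calC$ is the configuration of $\Sigma_0$ given by Proposition~\ref{prop: staudt}. The modules with a given dimension vector form an open subset of the module variety. After choosing bases at the vertices, this subset surjects onto $X_{52N}(\calC)$ for the appropriate dimension vector.
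\end{proof}

For any fixed finite dimensional algebra, Lemma~\ref{lem: bezout} bounds the number of components of the variety of $d$-dimensional modules by $2^{O(d^2)}$. So the corollary is optimal up to the constant in the exponent.

\section{The number of irreducible components}\label{sec: number}

\subsection{The lower bound}\

In this subsection $\bbK$ has characteristic zero.

\begin{Prop}\label{prop: lower}
There is a constant $\gamma>0$ such that $\comp(\Alg_n)\ge2^{\gamma n^{5/2}}$ for all large $n$.
\end{Prop}

\begin{proof}
Let $m_0$ be the size of $\Sigma_0$, and put
\[
s=\Big\lfloor\frac{\sqrt n}{10(m_0+1)}\Big\rfloor,\qquad N=\Big\lfloor\frac n{600}\Big\rfloor .
\]
Let $n$ be so large that $s,N\ge1$. Let $\Sigma$ consist of $s$ copies of $\Sigma_0$ which share only the variables $0$ and $1$. Then $\Sigma$ has size at most $sm_0$, and $\Sol_{52N}(\Sigma)=\Sol_{52N}(\Sigma_0)^s$. By Theorem~\ref{thm: many solutions}, this variety has at least $2^{sN^2}$ components.

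Let $\calC$ be the configuration of $\Sigma$ from Proposition~\ref{prop: staudt}. We have
\[
\dim B_\calC+5\cdot52N+1\le48s^2(m_0+1)^2+260N+1\le0.48\,n+0.44\,n+1\le n .
\]
Propositions~\ref{prop: modules to algebras} and \ref{prop: staudt} now give $\comp(\Alg_n)\ge2^{sN^2-n^2}$. As $n\to\infty$, the exponent is asymptotic to a positive multiple of $n^{5/2}$.
\end{proof}

\begin{Prop}\label{prop: Lie}
If $r\ge16n$, then $\comp(\Lie_r)\ge2^{-15r}\comp(\Alg_n)$.
\end{Prop}

\begin{proof}
Let $\calO\subseteq\Emb_r(\fsl_4)$ be the set of pairs $(\frg,\iota)$ such that the $\fsl_4$-module $\frg$ is the sum of $n$ copies of the adjoint module and a trivial module. The multiplicities of the weights are locally constant, so $\calO$ is open. By Lemma~\ref{lem: stable}, $\comp(\calO)\le2^{15r}\comp(\Lie_r)$.

The spaces $A=\Hom_{\fsl_4}(\fsl_4,\frg)$ form a vector bundle of rank $n$ over $\calO$. Let $E_{ij}$ be the matrix units. For $i\ne j$, the map $a\mapsto a(E_{ij})$ identifies $A$ with the weight space of $\frg$ of the same weight as $E_{ij}$. Hence the formula
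\[
[a(E_{12}),b(E_{23})]=(ab)(E_{13})
\]
defines a product on $A$, with unit element $\iota$. The group $\mathrm{SL}_4$ acts on $\frg$ by automorphisms. Applying signed permutation matrices, we find that $[a(E_{ij}),b(E_{jl})]=(ab)(E_{il})$ for all distinct $i,j,l$. Also $[a(E_{12}),c(E_{34})]=0$, since the sum of the two weights is not a weight of $\frg$. The Jacobi identity for $a(E_{12})$, $b(E_{23})$ and $c(E_{34})$ therefore reads $(ab)c=a(bc)$.

We obtain a morphism from the bundle of bases of $A$ to $\Alg_n$. It is surjective, because a given unital algebra $A$ arises from $\frg=\mathfrak{gl}_4(A)\oplus\bbK^{r-16n}$ with the obvious map $\iota$. Hence $\comp(\calO)\ge\comp(\Alg_n)$.
\end{proof}

\subsection{The upper bound}\

In this subsection the characteristic is arbitrary. The key point is a statement about all bilinear maps, associative or not.

\begin{Lem}\label{lem: bilinear}
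Let $V$ be an $n$-dimensional vector space with a bilinear product, and put $m=\min\{n,\,4\lfloor\sqrt n\rfloor+4\}$. Then $V$ has a basis $e_1,\dots,e_n$ such that
\[
e_ie_j\in\operatorname{span}\{e_ae_b\mid a,b\le m\}\qquad\text{for all }i,j>m .
\]
\end{Lem}

\begin{proof}
Put $\sigma=\lfloor\sqrt n\rfloor+1$, and let $(s,t)=(s_1,\dots,s_\sigma,t_1,\dots,t_\sigma)$ be a variable point of $V^{2\sigma}$. The products $s_at_b$ are $\sigma^2>n$ vectors in an $n$-dimensional space over the function field of $V^{2\sigma}$. So there are polynomial functions $c_{ab}$ on $V^{2\sigma}$, not all zero, such that
\begin{equation}\label{eq: relation}
\sum_{a,b}c_{ab}(s,t)\,s_at_b=0
\end{equation}
identically. After renumbering, we may assume that $c_{11}\ne0$.

For $u,u'\in V$, let $\partial_u$ be the derivative with respect to $s_1$ in the direction $u$, and let $\partial'_{u'}$ be the derivative with respect to $t_1$ in the direction $u'$. Applying $\partial_u\partial'_{u'}$ to \eqref{eq: relation} gives
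\[
c_{11}\,uu'+\Big(\sum_a(\partial_uc_{a1})\,s_a\Big)u'+u\Big(\sum_b(\partial'_{u'}c_{1b})\,t_b\Big)+\sum_{a,b}(\partial_u\partial'_{u'}c_{ab})\,s_at_b=0 .
\]
We evaluate this at a point $(s,t)$ where $c_{11}$ does not vanish. Let $V_1\subseteq V$ be the subspace of all $u$ with $\partial_uc_{a1}=0$ and $\partial'_uc_{1b}=0$ at this point, for all $a$ and $b$. It has codimension at most $2\sigma$. For $u,u'\in V_1$, the product $uu'$ lies in the span of the $s_at_b$.

Let $S$ be the span of the $s_a$, the $t_b$ and a complement of $V_1$. Then $\dim S\le m$ and $S+V_1=V$. Any basis of $S$, extended to a basis of $V$ by vectors of $V_1$, has the required property.
\end{proof}

\begin{Prop}\label{prop: upper}
With $m$ as in Lemma~\ref{lem: bilinear}, each of $\Ass_n$ and $\Lie_n$ has at most $(\mathrm e(m+2))^{2mn^2}$ irreducible components.
\end{Prop}

\begin{proof}
Call a pair of indices $(i,j)$ \emph{low} if $i\le m$ or $j\le m$, and \emph{high} otherwise. Let $x$ be a family of vectors $x_{ij}\in\bbK^n$ indexed by the low pairs. Let $y$ be a family of scalars $y_{ij}^{ab}$, where $(i,j)$ is high and $a,b\le m$. These data define a product on $\bbK^n$ by
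\[
e_ie_j=x_{ij}\quad\text{for }(i,j)\text{ low},\qquad e_ie_j=\sum_{a,b\le m}y_{ij}^{ab}\,x_{ab}\quad\text{for }(i,j)\text{ high}.
\]
There are at most $2mn^2$ coordinates in $x$ and at most $m^2n^2$ in $y$. Let $Z$ be the variety of pairs $(x,y)$ for which the product is associative. By Lemma~\ref{lem: bilinear}, change of basis gives a surjection $\GL_n\times Z\to\Ass_n$. So $\comp(\Ass_n)\le\comp(Z)$.

Call an expression \emph{admissible} if its coordinates have degree at most $2$ in $x$ and at most $1$ in $y$. We claim that $Z$ is defined by admissible equations. Every product $e_ie_j$ has degree at most $1$ in $x$ and at most $1$ in $y$. If $(i,j)$ is low, then $e_ie_j$ does not involve $y$, so $(e_ie_j)e_l$ and $e_l(e_ie_j)$ are admissible for all $l$. In particular, the equations $(e_ie_j)e_l=e_i(e_je_l)$ with $j\le m$ are admissible. Once these hold, we have
\[
(e_ie_j)e_l=\sum_{a,b\le m}y_{ij}^{ab}\,e_a(e_be_l),\qquad
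e_l(e_ie_j)=\sum_{a,b\le m}y_{ij}^{ab}\,(e_le_a)e_b
\]
for every high pair $(i,j)$. The expressions $e_a(e_be_l)$ and $(e_le_a)e_b$ involve only low pairs, so they are quadratic in $x$ and free of $y$. Thus the right-hand sides are admissible. Substituting them into the remaining associativity equations proves the claim.

For Lie algebras, the equations $e_ie_i=0$ and $e_ie_j+e_je_i=0$ are admissible. So are the Jacobi identities in which at least two of the three indices are at most $m$. Once these hold, we have
\[
(e_ie_j)e_l=\sum_{a,b\le m}y_{ij}^{ab}\,\big(e_a(e_be_l)-e_b(e_ae_l)\big)
\]
for every high pair $(i,j)$. Substituting this makes the remaining Jacobi identities admissible.

In both cases, Lemma~\ref{lem: bezout} bounds the number of components by
\[
2^{2mn^2}\binom{2mn^2+m^2n^2}{2mn^2}\le\Big(2\,\mathrm e\,\frac{m+2}2\Big)^{2mn^2}=(\mathrm e(m+2))^{2mn^2}.\qedhere
\]
\end{proof}

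We can now combine the two bounds.

\begin{Thm}\label{thm: main}
Let $X_n$ be one of $\Alg_n$, $\Ass_n$ and $\Lie_n$. In every characteristic,
\[
\comp(X_n)\le n^{(4+o(1))\,n^{5/2}}.
\]
In characteristic zero, there is a constant $\gamma>0$ such that $\comp(X_n)\ge2^{\gamma n^{5/2}}$ for all large $n$.
\end{Thm}

\begin{proof}
Since $\Alg_n$ is open in $\Ass_n$, we have $\comp(\Alg_n)\le\comp(\Ass_n)$. The upper bound follows from Proposition~\ref{prop: upper}, because $m=(4+o(1))\sqrt n$ and $\mathrm e(m+2)=n^{1/2+o(1)}$. The lower bound for $\Alg_n$ and $\Ass_n$ is Proposition~\ref{prop: lower}. For $\Lie_n$ it follows, with a smaller constant, from Proposition~\ref{prop: Lie} applied to $\Alg_{\lfloor n/16\rfloor}$.
\end{proof}

\begin{Rmk}
We end with three points that our arguments leave open.
\begin{itemize}
\item[(1)] The two bounds for $\log\comp(X_n)$ differ by a factor of order $\log n$. It comes from the binomial coefficient in Lemma~\ref{lem: bezout}, and we do not know whether it can be removed.
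\item[(2)] For associative algebras, characteristic zero is used only in Theorem~\ref{thm: many solutions}. A system with the same growth in characteristic $p$ would give the lower bound for $\Alg_n$ in that characteristic.
\item[(3)] The equations $e_ie_j=e_je_i$ are admissible, so the upper bound also holds for commutative associative algebras. We do not prove a lower bound in that case.
\end{itemize}
\end{Rmk}

\end{document}
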